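\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\ml}{\mathcal}
\newcommand{\mb}{\mathbb}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\XX}{\mathbf{X}}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\curl}{curl}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{coro}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title[Weak shocks in three-dimensional thermoviscous flow]{Weak shocks in three-dimensional thermoviscous flow: global regularity and Landau's law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study outgoing sound pulses in $\mb{R}^3$, without any symmetry, for the Navier--Stokes--Fourier system and for Blackstock's model with its original nonlinearity. The wave front is any smooth closed surface of positive curvature, dilated by a large factor $T$. The pulse has unit length, Mach number of order $1/T$ and an arbitrary smooth profile of zero mean. The Gol'dberg number may be as large as $T^c$, where $c>0$ is an absolute constant, so that the pulse steepens into shocks. We prove that the solutions are smooth for all time and are described, uniformly in time, by a Burgers equation along the rays. In the vanishing viscosity limit this justifies weakly nonlinear geometric optics after the formation and collision of shocks. It also shows that the dissipation does not vanish, and it yields Landau's N-wave of height $t^{-1}(\ln t)^{-1/2}$. The main step turns Oleinik's one-sided bound into a three-dimensional stability estimate in $H^{-1}$.
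\end{abstract}
\maketitle

\section{Introduction}
\subsection{Background of Blackstock's model}
Sound of finite amplitude in a perfect gas obeys the \emph{Navier--Stokes--Fourier system}. In units where the gas at rest has density, temperature and sound speed equal to one, it reads
\begin{align}\label{NSF}
\begin{cases}
\rho_t+\diver(\rho u)=0,\\
\rho(u_t+u\cdot\nabla u)+\gamma^{-1}\nabla(\rho\theta)=\nu Lu,\\
\rho(\theta_t+u\cdot\nabla\theta)+(\gamma-1)\rho\theta\diver u=\gamma\kappa\Delta\theta+\gamma(\gamma-1)\nu\,\mb{S}:\nabla u,
\end{cases}
\end{align}
with $\mb{S}=\nabla u+\nabla u^{\mathrm{T}}+(b-2)(\diver u)I$ and $Lu=\diver\mb{S}=\Delta u+(b-1)\nabla\diver u$. The ratio of specific heats $\gamma>1$, the viscosity number $b\geqslant4/3$ and the Prandtl number $\mathrm{Pr}>0$ are fixed. The kinematic viscosity $\nu$ is small. It determines the thermal diffusivity $\kappa=\nu/\mathrm{Pr}$ and the diffusivity of sound $\delta=b\nu+(\gamma-1)\kappa$.

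Blackstock \cite{Bl} replaced \eqref{NSF} by one equation for a velocity potential, $u=-\nabla\psi$:
\begin{align}\label{Black}
&(\partial_t-\kappa\Delta)(\psi_{tt}-\Delta\psi-\delta\Delta\psi_t)+\kappa(\gamma-1)(b\nu-\kappa)\Delta^2\psi_t\notag\\
&\qquad=\partial_t\left(\partial_t|\nabla\psi|^2+(\gamma-1)\psi_t\Delta\psi\right).
\end{align}
Small solutions of variants of \eqref{Black} on bounded domains were studied in \cite{BK,BM,KT}. For the Cauchy problem, Chen, Ikehata and Palmieri \cite{CIP} obtained optimal estimates and singular limits for the linear equation; see also \cite{CT}. They also constructed global small solutions after simplifying the nonlinearity by the substitution $\psi_{tt}\approx\Delta\psi$. For the related Kuznetsov and Westervelt equations we refer to \cite{BW}.

The global solutions in these works, like the classical ones of \eqref{NSF} in \cite{MN,Da1}, are small compared with the dissipation. Dispersion allows larger acoustic data \cite{Da2,Fu}, but in a regime where the sound wave remains linear to leading order. The comparison of the isentropic Navier--Stokes system with the Kuznetsov equation in \cite{DKR} assumes that the viscosity is of the order of the Mach number $\epsilon$, and holds on times of order $1/\epsilon$.

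\subsection{Weak shocks}
The characteristic phenomenon of nonlinear acoustics lies outside these regimes. Consider a pulse of unit length and Mach number $1/T$, on a diverging front whose radii of curvature are of order $T\gg1$. It steepens over a time of order $T$ and is absorbed over a time of order $1/\nu$. The ratio of the two times is the \emph{Gol'dberg number}
\begin{align*}
\Lambda:=\frac{1}{\nu T}.
\end{align*}
For $\Lambda\gg1$, the formal theory \cite{La,Wh,Cr,HK} predicts that the profile follows a Burgers equation along each ray. Shocks should form and merge, and an N-wave should remain, whose height decays like $t^{-1}(\ln t)^{-1/2}$. The last assertion is \emph{Landau's law}.

Geometric optics with shocks has been justified for conservation laws in one space dimension \cite{DM}. In several dimensions, the general theory \cite{JMR,AR} stops before the profile breaks. For the Euler equations, the formation of singularities is well understood \cite{Si,CM}. The subsequent birth of a shock has been described in spherical symmetry \cite{Yi} and, locally in time, in a restricted model \cite{Ch}. Ginsberg and Rodnianski \cite{GR} proved Landau's law in the irrotational model, for data that already contain two shocks and are close to a spherical N-wave.

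On the viscous side, \cite{GMWZ} gives the inviscid limit near one given smooth multidimensional shock. The recent papers \cite{HX,Wa,CCVW} treat planar shocks, and \cite{CG,ACG} follow one-dimensional solutions up to the first singularity. We know of no result that follows a three-dimensional flow without symmetry from smooth data through the formation and collision of shocks, with viscosity negligible in the limit.

\subsection{Main purposes of the paper}
We prove such a result for both \eqref{NSF} and \eqref{Black}, in the range
\begin{align}\label{range}
T^{-1-c}\leqslant\nu\leqslant T^{-1},\qquad\mbox{that is,}\qquad 1\leqslant\Lambda\leqslant T^c.
\end{align}
The exponent $c>0$ does not depend on the front, the profile or the gas. Becker's assumption $\delta=\gamma b\nu$ is not used.

Our first purpose is global regularity. Theorem \ref{Thm_Global} states that an outgoing pulse, with any smooth zero-mean profile on any positively curved front, generates a global smooth solution. The pulse has $L^2$ norm of order one, and the solution differs from the viscous Burgers profile by $O(\Lambda^K/T)$ in $H^N$ for all time. Nothing is assumed about the number of shocks, the way they form or their collisions.

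Our second purpose is the limit $T,\Lambda\to\infty$. Theorem \ref{Thm_Landau} gives convergence to the entropy solution of the inviscid Burgers equation, identifies the limit of the dissipation, and derives Landau's law.

The difficulty is that the Lipschitz norm of the shock layers has time integral of order $\Lambda$. A direct energy estimate therefore loses a factor $\mathrm{e}^{C\Lambda}$, and reaches only $\Lambda\lesssim\ln T$. We reduce this loss to a power of $\Lambda$. For a scalar law, Oleinik's one-sided bound \cite{Ol} gives stability in a negative norm. This is Tadmor's idea \cite{Ta}, and it is related to the antiderivative method for shock profiles \cite{Go}. In our system the scalar argument applies only to the part of a perturbation that travels with the pulse. We show that all other parts cross the pulse too quickly to matter, using Alinhac's ghost weight \cite{Al}. Viscosity then upgrades the $H^{-1}$ bound to $H^N$ at a polynomial cost. To control the nonlinear terms for all time we use Strichartz estimates, as in the low Mach number theory \cite{Da2}.

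\medskip
\noindent\textbf{Notation:} We fix an integer $N\geqslant6$. We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and scalar product of $L^2(\mb{R}^3)$, $\|\cdot\|_k$ for the $H^k$ norm, and $\langle q\rangle=(1+q^2)^{1/2}$. The operators $\mb{P}$ and $\mb{Q}=I-\mb{P}$ project onto divergence-free fields and gradients. Constants in $\lesssim$ and $\approx$ may depend on $N$, the gas, the front, the profile and the constant $C_0$ in \eqref{data}, but not on $T,\nu,t$. We write
\begin{align*}
A\preceq B\quad\mbox{if}\quad A\lesssim\Lambda^KB\ \mbox{ with $K$ depending only on $N$.}
\end{align*}
Only finitely many exponents $K$ occur. We choose $c$ in \eqref{range} so that $Kc\leqslant1/50$ for all of them, and then take $T$ large. Time starts at $t=T$. The width of the pulse is measured by $\mu:=(1+\nu t)^{1/2}$, which satisfies
\begin{align}\label{mu}
\Lambda^{-1}\leqslant\nu t\leqslant\mu^2\leqslant2\Lambda\nu t=\frac{2t}{T},\qquad\int_T^\infty\frac{\mathrm{d}t}{t\mu}\preceq1.
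\end{align}

\section{Outgoing pulses and asymptotic profiles}
\subsection{A common form of the two models}
For $U=(\sigma,u,\vartheta)\in\mb{R}\times\mb{R}^3\times\mb{R}$, let $U':=(u,\vartheta)$ and $p:=(\sigma+\vartheta)/\gamma$. Both models take the form
\begin{align}\label{sys}
U_t+\ml{A}U-\nu\ml{B}U=\ml{N}(U):=Q(U,\nabla U)+\nu G(U),
\end{align}
where
\begin{align*}
\ml{A}U=\big(\diver u,\ \nabla p,\ (\gamma-1)\diver u\big),\qquad\ml{B}U=\big(0,\ Lu,\ \gamma\,\mathrm{Pr}^{-1}\Delta\vartheta\big).
\end{align*}
For \eqref{NSF} we put $\sigma=\ln\rho$ and $\vartheta=\theta-1$, and find
\begin{align}\label{QNSF}
\begin{split}
Q&=-\big(u\cdot\nabla\sigma,\ u\cdot\nabla u+\gamma^{-1}\vartheta\nabla\sigma,\ u\cdot\nabla\vartheta+(\gamma-1)\vartheta\diver u\big),\\
G&=(\mathrm{e}^{-\sigma}-1)\ml{B}U+\big(0,\ 0,\ \gamma(\gamma-1)\mathrm{e}^{-\sigma}\mb{S}:\nabla u\big).
\end{split}
\end{align}
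For \eqref{Black} we take
\begin{align}\label{QB}
\begin{split}
Q&=-\gamma\big(0,\ 0,\ 2u\cdot\nabla p+(\gamma-1)p\diver u\big),\\
G&=\gamma\big(0,\ 0,\ 2u\cdot Lu+(\gamma-1)b(\diver u)^2\big).
\end{split}
\end{align}
To see the connection, let $U$ solve \eqref{sys}, \eqref{QB} with $u(T)=-\nabla\psi_0$. Then $\curl u$ solves the heat equation and hence vanishes. So $u=-\nabla\psi$ with $\psi:=\psi_0+\int_T^t(p-b\nu\diver u)\dd t'$, and the system becomes
\begin{align}\label{equiv}
\begin{split}
&\sigma_t=\Delta\psi,\qquad\sigma+\vartheta=\gamma(\psi_t-b\nu\Delta\psi),\\
&\vartheta_t-\gamma\kappa\Delta\vartheta=(\gamma-1)\Delta\psi+\gamma\left(\partial_t|\nabla\psi|^2+(\gamma-1)\psi_t\Delta\psi\right).
\end{split}
\end{align}
Given the first line, the time derivative of the second line is $\gamma$ times \eqref{Black}. Thus \eqref{sys}, \eqref{QB} is equivalent to \eqref{Black}, with the initial values of $\psi_t$ and $\psi_{tt}$ read off from \eqref{equiv} at $t=T$.

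Let $S:=\mathrm{diag}\big(\gamma^{-1},I,(\gamma(\gamma-1))^{-1}\big)$. Then $S\ml{A}$ is skew-adjoint, and $-\langle S\ml{B}U,U\rangle\approx\|\nabla U'\|^2$. For $\omega\in\mb{S}^2$, let $\ml{A}(\omega)$ and $\ml{B}(\omega)$ be the matrices obtained by replacing $\partial_j$ with $\omega_j$. The matrix $\ml{A}(\omega)$ is symmetric with respect to $S$ and has the eigenvalues $1,0,-1$. The eigenvalue $1$ is simple. Its eigenvector and the associated projections are
\begin{align*}
\ee:=(1,\omega,\gamma-1),\qquad\ell(U):=\tfrac12S\ee\cdot U=\tfrac12(p+\omega\cdot u),\qquad\Pi U:=U-\ell(U)\ee.
\end{align*}
In particular, $\ml{A}(\omega)-I$ is invertible on $\ker\ell$, and
\begin{align}\label{coercive}
S(I-\ml{A}(\omega))U\cdot U\gtrsim|\Pi U|^2.
\end{align}
Write $\omega\otimes\ee$ for the gradient with entries $\omega_j\ee$, and $Q_\omega:=Q(\ee,\omega\otimes\ee)$. Direct computation gives, for both models,
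\begin{align}\label{coeff}
\ell(Q_\omega)=-g,\qquad\nu\,\ell(\ml{B}(\omega)\ee)=D,\qquad\mbox{where}\quad g:=\frac{\gamma+1}{2},\quad D:=\frac{\delta}{2}\approx\nu.
\end{align}
Apart from \eqref{coeff}, we use only the following properties of the nonlinearity.
\begin{itemize}
\item $Q$ is bilinear, and its first component is $-u\cdot\nabla\sigma$ or $0$.
\item The first component of $G$ is zero, and $G=\sum G^{jk}(U)\partial_j\partial_kU'+\widetilde{G}(U)(\nabla U,\nabla U)$ with smooth coefficients and $G^{jk}(0)=0$.
\end{itemize}

\subsection{The wave front}
Let $\Sigma$ be a smooth closed surface of positive curvature. Let $x_\Sigma(\omega)$ be its point with outer normal $\omega$, and $\varrho_1(\omega),\varrho_2(\omega)$ the principal radii there. With $d_T$ the signed distance to $T\Sigma$, positive outside, we put
\begin{align*}
q:=d_T(x)-(t-T),\qquad\omega:=\nabla d_T(x).
\end{align*}
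The function $q$ is Lipschitz on $\mb{R}^3$, and $|\omega|=1$ almost everywhere. Fix a small $c_0=c_0(\Sigma)>0$. In the layer $|q|\leqslant2c_0t$, the pair $(q,\omega)$ is a smooth system of coordinates, with
\begin{align*}
x=Tx_\Sigma(\omega)+(t-T+q)\omega,\qquad\mathrm{d}x=r^2\dd q\dd\omega,\qquad r^2:=\prod_{i=1,2}\big(T\varrho_i+t-T+q\big).
\end{align*}
For the unit sphere, $r=|x|$ and $q=|x|-t$. In general $r$ depends only on $x$, and $r/t$ is a smooth positive function of $(T/t,q/t,\omega)$ on a compact set. Moreover, $\partial_q=\omega\cdot\nabla$, $\partial_q\omega=0$, and
\begin{align}\label{geom}
\nabla=\omega\partial_q+t^{-1}\ml{V}_1,\qquad\Delta=r^{-2}\partial_qr^2\partial_q+t^{-2}\ml{V}_2.
\end{align}
Here $\ml{V}_1,\ml{V}_2$ differentiate only in $\omega$ and have smooth coefficients in $(T/t,q/t,\omega)$. A dot denotes the time derivative at fixed $(q,\omega)$, so that $\partial_th=\dot h-\partial_qh$.

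\subsection{Estimates for the Burgers profile}
Fix $\Psi_0\in\ml{C}_0^\infty(\mb{R}\times\mb{S}^2)$ and put $f_0:=-\partial_q\Psi_0$. Thus $f_0$ is any smooth compactly supported profile with $\int f_0\dd q=0$. Let
\begin{align*}
\beta(t,\omega):=\frac{g}{r|_{q=0}}\approx\frac1t,\qquad\tau(t,\omega):=\int_T^t\beta\dd t'\approx\ln\frac{t}{T}.
\end{align*}
All angular derivatives of $\beta$ are $O(1/t)$. We define $\Psi$ and $f:=-\Psi_q$ by
\begin{align}\label{Burgers}
\dot\Psi=\tfrac12\beta\Psi_q^2+D\Psi_{qq},\quad\Psi(T)=\Psi_0,\qquad\mbox{so that}\qquad\dot f+\beta ff_q=Df_{qq}.
\end{align}
This scalar parabolic problem, with $\omega$ as a parameter, has a global smooth solution that decreases rapidly in $q$.

\begin{lemma}\label{Lem_Profile}
For $t\geqslant T$ we have
\begin{align}\label{Oleinik}
f_q\leqslant C(1+\tau)^{-1},\qquad|f|\leqslant C(1+\tau)^{-1/2}.
\end{align}
Moreover, for all $a,i,j\geqslant0$,
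\begin{align}\label{tame}
|\partial_q^a\nabla_\omega^i\Psi|+t|\partial_q^a\nabla_\omega^i\dot\Psi|\preceq\mu^{-a}\langle q/\mu\rangle^{-j},
\end{align}
where the power of $\Lambda$ depends only on $a$ and $i$.
\end{lemma}
\begin{proof}
The function $z=f_q$ solves $\dot z+\beta fz_q+\beta z^2=Dz_{qq}$, and so does $(C^{-1}+\tau)^{-1}$. The comparison principle gives the first bound in \eqref{Oleinik}. If $f_q\leqslant M$, then integrating $f$ over an interval of length $|f(q)|/M$ next to $q$ gives $f(q)^2\leqslant4M\sup|\Psi|$. Since $\sup|\Psi|\leqslant\sup|\Psi_0|$, the second bound follows.

Put $m:=\langle q/\mu\rangle^{-j}$. Let $\ml{M}V:=\dot V-DV_{qq}+\tilde\beta V_q$, where $|\tilde\beta|\lesssim t^{-1}(1+\tau)^{-1/2}$. For rapidly decreasing $V$ with fixed initial value in $\ml{C}_0^\infty$, we claim that
\begin{align}
|\ml{M}V|\preceq t^{-1}\mu^{-2}m\quad&\Longrightarrow\quad|V|\preceq m,\label{claim1}\\
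|V|+t|\ml{M}V|\preceq\mu^{-a}m\quad&\Longrightarrow\quad|V_q|\preceq\mu^{-a-1}m.\label{claim2}
\end{align}

For \eqref{claim1}, let $\tilde\mu^2:=1+2(j+2)Dt$ and $\tilde m:=\langle q/\tilde\mu\rangle^{-j}\approx m$. With $y=q/\tilde\mu$,
\begin{align*}
D\tilde m_{qq}\leqslant j(j+2)D\tilde\mu^{-2}y^2\langle y\rangle^{-2}\tilde m=\dot{\tilde m},\qquad|\tilde m_q|\lesssim\mu^{-1}\tilde m.
\end{align*}
Splitting the integral at $t=1/\nu=\Lambda T$, we find
\begin{align*}
\int_T^\infty\mu^{-1}\sup|\tilde\beta|\dd t\lesssim(1+\ln\Lambda)^{1/2},\qquad\mbox{and}\qquad\exp\big(C(1+\ln\Lambda)^{1/2}\big)\lesssim\Lambda.
\end{align*}
We compare $\pm V$ with a multiple $C\Lambda^K$ of the function
\begin{align*}
\tilde m\exp\Big(C\int_T^t\mu^{-1}\sup|\tilde\beta|\dd t'\Big)\Big(1+\int_T^t\frac{\mathrm{d}t'}{t'\mu^2}\Big).
\end{align*}
Together with \eqref{mu}, this proves \eqref{claim1}.

For \eqref{claim2}, let $h:=\epsilon t/\Lambda$ with a small constant $\epsilon$, and $t_0:=\max\{T,t-h\}$. Duhamel's formula gives
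\begin{align*}
V_q(t)=\partial_q\mathrm{e}^{D(t-t_0)\partial_q^2}V(t_0)+\int_{t_0}^t\partial_q\mathrm{e}^{D(t-t')\partial_q^2}\big(\ml{M}V-\tilde\beta V_q\big)(t')\dd t'.
\end{align*}
On $[t_0,t]$ the weights $\mu$ and $m$ vary by bounded factors. The heat kernels have width $\lesssim\mu$, so they preserve the weight $m$. If $t_0>T$, the first term is $\preceq(\nu h)^{-1/2}\mu^{-a}m\preceq\mu^{-a-1}m$. If $t_0=T$, then $\mu\approx1$ and the same bound follows from the initial value. In the integral we use
\begin{align*}
\frac1t\int_{t_0}^t\frac{\mathrm{d}t'}{(\nu(t-t'))^{1/2}}\lesssim\Big(\frac{\epsilon}{\Lambda\nu t}\Big)^{1/2}\lesssim\frac{\epsilon^{1/2}}{\mu}.
\end{align*}
Hence the supremum $M$ of $\mu^{a+1}|V_q|/m$ over any bounded time interval starting at $T$ satisfies $M\leqslant C\epsilon^{1/2}M+C_\epsilon\Lambda^K$. This proves \eqref{claim2}.

Now let $V=\partial_q^a\Omega^i\Psi$, where $\Omega^i$ is a product of $i$ rotation fields on $\mb{S}^2$. We prove $|V|+\mu|V_q|\preceq\mu^{-a}m$ by induction on $a+i$. For $V=\Psi$ we have $\ml{M}V=0$ with $\tilde\beta=\beta f/2$. Otherwise we take $\tilde\beta=\beta f$. Then $\ml{M}V$ is a sum of terms
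\begin{align*}
(\Omega^{i_0}\beta)\,(\partial_q^{a_1+1}\Omega^{i_1}\Psi)\,(\partial_q^{a_2+1}\Omega^{i_2}\Psi),\qquad a_1+a_2=a,\quad a_l+i_l<a+i\ \ (l=1,2),
\end{align*}
so $|\ml{M}V|\preceq t^{-1}\mu^{-a-2}m$ by the induction hypothesis. The bound for $V$ follows from \eqref{claim1} if $a=0$, and from the induction hypothesis if $a\geqslant1$. The bound for $V_q$ then follows from \eqref{claim2}. Finally, \eqref{Burgers} and $Dt\lesssim\mu^2$ give the bound for $\dot\Psi$.
\end{proof}

\subsection{The approximate solution}
Let $\chi$ be a smooth function with values in $[0,1]$, equal to $1$ on $[-c_0,c_0]$ and supported in $(-2c_0,2c_0)$. The leading profile is
\begin{align}\label{Ustar}
U^*:=r^{-1}\varphi\,\ee,\qquad\varphi:=\chi(q/t)f.
\end{align}
For a function $h$ on the layer, we write $h\in\ml{O}_k$ if
\begin{align*}
|(\mu\partial_q)^a\nabla_\omega^ih|\preceq t^{-k}\langle q/\mu\rangle^{-j}\quad\mbox{for all }a,i,j.
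\end{align*}
Only finitely many indices, depending on $N$, will be used. Lemma \ref{Lem_Profile} says that $\Psi\in\ml{O}_0$ and $\dot\Psi\in\ml{O}_1$. By \eqref{geom} and \eqref{mu}, $h\in\ml{O}_k$ implies
\begin{align}\label{rules}
\nabla h\in\mu^{-1}\ml{O}_k,\qquad\nabla h-\omega\partial_qh\in\ml{O}_{k+1},\qquad\nu\nabla^2h\in\ml{O}_{k+1}.
\end{align}
If in addition $h$ is supported in the layer, then
\begin{align}\label{Lp}
\|h\|_{W^{l,n}}\preceq t^{-k}(t^2\mu)^{1/n}\qquad\mbox{for }2\leqslant n\leqslant\infty.
\end{align}

\begin{prop}\label{Prop_App}
For each of the two models there is $U^{\mathrm{a}}$, supported in the layer, such that $U^{\mathrm{a}}-U^*\in\ml{O}_2$ and
\begin{align*}
R:=U^{\mathrm{a}}_t+\ml{A}U^{\mathrm{a}}-\nu\ml{B}U^{\mathrm{a}}-\ml{N}(U^{\mathrm{a}})\in\ml{O}_3.
\end{align*}
Consequently, $U^{\mathrm{a}}\in\mu^{-1}\ml{O}_1$ and
\begin{align}\label{Rest}
\int_T^\infty\|R\|_{N+1}\dd t\preceq T^{-1},\qquad\int_T^\infty\|R\|_{W^{2,4}}\dd t\preceq T^{-3/2}.
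\end{align}
\end{prop}
\begin{proof}
Let $U^0:=\big(f/r,-\nabla(\Psi/r),(\gamma-1)f/r\big)$, so that $U^0-f\ee/r\in\ml{O}_2$. In the following, $\equiv$ means equality modulo $\ml{O}_3$. By \eqref{geom} we have $\Delta(\Psi/r)\equiv-f_q/r$. Also $\partial_t(f/r)=(\dot f-f_q)/r$ and $\partial_t(\Psi/r)=(\dot\Psi+f)/r$. The velocity component of $(\partial_t+\ml{A})U^0$ is therefore $-\nabla(\dot\Psi/r)\equiv\dot f\omega/r$. Altogether,
\begin{align*}
(\partial_t+\ml{A})U^0\equiv\frac{\dot f}{r}\ee,\qquad\nu\ml{B}U^0\equiv\frac{\nu f_{qq}}{r}\ml{B}(\omega)\ee.
\end{align*}
By \eqref{coeff}, there are smooth vectors $\ee_1(\omega),\ee_2(\omega)$ with
\begin{align*}
(\ml{A}(\omega)-I)\ee_1=g\ee+Q_\omega,\qquad(\ml{A}(\omega)-I)\ee_2=\ml{B}(\omega)\ee-\nu^{-1}D\ee.
\end{align*}
Put $U^1:=f^2\ee_1/(2r^2)+\nu f_q\ee_2/r$. Then $U^1\in\ml{O}_2$ and $\dot U^1\in\ml{O}_3$, and \eqref{rules} gives
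\begin{align*}
&(\partial_t+\ml{A})U^1\equiv(\ml{A}(\omega)-I)\Big(\frac{ff_q}{r^2}\ee_1+\frac{\nu f_{qq}}{r}\ee_2\Big),\\
&\nu\ml{B}U^1\equiv0,\qquad\ml{N}(U^0+U^1)\equiv\frac{ff_q}{r^2}Q_\omega.
\end{align*}
Modulo $\ml{O}_3$, the residual of $U^0+U^1$ is thus
\begin{align*}
\frac1r\Big(\dot f+\frac{g}{r}ff_q-Df_{qq}\Big)\ee=\frac1r\Big(\frac{g}{r}-\beta\Big)ff_q\,\ee.
\end{align*}
This lies in $\ml{O}_3$, because $g/r-\beta$ is $qt^{-2}$ times a smooth function of $(T/t,q/t,\omega)$. We set $U^{\mathrm{a}}:=\chi(q/t)(U^0+U^1)$. Where $\chi\neq1$ we have $|q|/\mu\gtrsim t^{1/2}$, so the cut-off changes the residual only by terms in $\ml{O}_3$. Finally, \eqref{Rest} follows from \eqref{Lp} and $\mu^2\leqslant2t/T$.
\end{proof}

\section{Global well-posedness through shock formation}
We prescribe the initial value
\begin{align}\label{data}
U(T)=r^{-1}f_0\,\ee+W_0,\qquad W_0\in H^\infty,\qquad\|W_0\|_{N+1}+T^{1/2}\|W_0\|_{W^{2,4}}\leqslant\frac{C_0}{T}.
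\end{align}

\begin{theorem}\label{Thm_Global}
For every $N\geqslant6$ there are $K,c>0$, depending only on $N$ and with $Kc\leqslant1/50$, such that the following holds. Let $\Sigma$, $\Psi_0$ and $C_0$ be arbitrary. If $T$ is sufficiently large and $\nu$ satisfies \eqref{range}, then the system \eqref{sys}, with either \eqref{QNSF} or \eqref{QB} and with data \eqref{data}, has a unique global solution $U\in\ml{C}([T,\infty),H^\infty)$. It satisfies
\begin{align}
\sup_{t\geqslant T}\|U-U^*\|_N+\Big(\nu\int_T^\infty\|\nabla(U-U^*)\|_N^2\dd t\Big)^{1/2}&\lesssim\Lambda^KT^{-1},\label{main1}\\
\Big(\int_T^\infty\|U-U^*\|_{W^{1,\infty}}^2\dd t\Big)^{1/2}&\lesssim\Lambda^KT^{-3/4},\label{main2}
\end{align}
where $U^*$ is the Burgers profile \eqref{Ustar}.
\end{theorem}

\begin{remark}
The irrotational isentropic data
\begin{align*}
\rho=1+f_0/r,\qquad u=-\nabla(\Psi_0/r),\qquad\theta=\rho^{\gamma-1}
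\end{align*}
satisfy \eqref{data}. One may add any smooth perturbation of size $T^{-3/2}$ in $H^{N+1}$, including vorticity and entropy. The profile $\Psi_0$ need not be small. If it is nonzero, the data have norm of order one in every $H^k$, whereas $\nu\leqslant1/T$.
\end{remark}
\begin{remark}
For $\Psi_0\neq0$ and $T\leqslant t\leqslant2T$, the norms in \eqref{main1} and \eqref{main2} of $U^*$ itself are at least of order $1$ and $T^{-1/2}$. Both errors are therefore smaller than the pulse by a power of $T$. Since \eqref{main1} controls derivatives, it also resolves the interior of the shock layers.
\end{remark}

\begin{coro}\label{Coro}
Assume in addition that $u(T)=-\nabla\psi_0$ with $\psi_0\in H^\infty$. Then Blackstock's model \eqref{Black}, with the data given by \eqref{equiv}, has a global smooth solution $\psi$. The solution $(\rho,u,\theta)$ of \eqref{NSF} with the same $U(T)$ satisfies
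\begin{align*}
\sup_{t\geqslant T}\Big(\|u+\nabla\psi\|_N+\Big\|\frac{\rho\theta-1}{\gamma}-\psi_t+b\nu\Delta\psi\Big\|_N\Big)\preceq T^{-1}.
\end{align*}
\end{coro}
\begin{proof}
The profile $U^*$ is the same for both models, so we may subtract the two estimates \eqref{main1}. Moreover, $\|\rho\theta-1-\sigma-\vartheta\|_N\lesssim\|U\|_{L^\infty}\|U\|_N\preceq T^{-1}$.
\end{proof}

\subsection{Strategy of the proof}
When $\|U\|_{L^\infty}$ is small, \eqref{sys} is a transport equation for $\sigma$ coupled to a strongly parabolic system for $U'$. For fixed $\nu$, the standard local theory \cite{Ka,MN} gives a unique solution in $\ml{C}([T,t_*],H^\infty)$. It can be continued as long as $U$ remains small in $L^\infty$ and bounded in $H^{N+1}$. The difference $W:=U-U^{\mathrm{a}}$ solves
\begin{align}\label{Weq}
W_t+\ml{A}W-\nu\ml{B}W=H:=H_1+H_2-R,
\end{align}
where
\begin{align*}
H_1:=\ml{N}(U^{\mathrm{a}}+W)-\ml{N}(U^{\mathrm{a}})-\ml{N}(W),\qquad H_2:=\ml{N}(W).
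\end{align*}
By \eqref{data}, \eqref{Lp} and Proposition \ref{Prop_App},
\begin{align}\label{Wdata}
\|W(T)\|_{N+1}\preceq T^{-1},\qquad\|W(T)\|_{W^{2,4}}\preceq T^{-3/2}.
\end{align}
We denote the components of $W$ by $W_\sigma,W_u,W_\vartheta$, and set
\begin{align*}
A:=\|U^{\mathrm{a}}\|_{W^{N+2,\infty}}\preceq\frac{1}{t\mu},\qquad w:=\|W\|_{W^{1,\infty}},\qquad\ml{D}:=\|\nabla W\|_N^2+\nu^2\|\nabla^2W'\|_N^2.
\end{align*}
The two quantities to be controlled are
\begin{align*}
\EE^2:=\sup_{[T,t_*]}\left(\|W\|_N^2+\nu^2\|\nabla W\|_N^2\right)+\nu\int_T^{t_*}\ml{D}\dd t,\qquad\XX^2:=\frac1\nu\int_T^{t_*}w^2\dd t.
\end{align*}
We assume
\begin{align}\label{boot}
\EE\leqslant T^{-1/2},\qquad\XX\leqslant T^{-1/8},
\end{align}
so that $A+w$ is small. We will improve these bounds to $\EE\preceq T^{-1}$ and $\XX\preceq T^{-1/4}$. The energy estimate controls $\EE$ by the $H^{-1}$ norm of $W$ during the shock phase. The $H^{-1}$ estimate in turn involves $\EE$, but only with a factor that is a negative power of $T$. The bound for $\XX$ comes from dispersion.

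\subsection{Estimates of nonlinear terms}
\begin{lemma}\label{Lem_NL}
Under \eqref{boot} we have
\begin{align}
&\|H_1\|_3\preceq(t\mu)^{-1}\|W\|_N,\qquad\sum_{|\alpha|\leqslant3}\|\langle q\rangle\partial^\alpha H_1\|\preceq t^{-1}\|W\|_N,\label{H1}\\
&\|H_2\|_3\lesssim w\|\nabla W\|_N,\qquad\|H_2\|_{W^{2,4}}\lesssim w^{3/2}\|\nabla W\|_N^{1/2}.\label{H2}
\end{align}
The sum $J:=H_1+H_2$ satisfies
\begin{align}
\|J\|_N&\lesssim A\|W\|_N+(A+w)\ml{D}^{1/2},\label{J1}\\
|\langle\partial^\alpha J_\sigma,\partial^\alpha W_\sigma\rangle|&\lesssim(A+w)\|W\|_{N+1}\|\nabla W\|_N\qquad(1\leqslant|\alpha|\leqslant N+1).\label{J2}
\end{align}
\end{lemma}
\begin{proof}
By Taylor's formula, each term of $H_1$ contains a factor $\nabla^iU^{\mathrm{a}}$ and a factor $\nabla^jW$, with $i,j\leqslant2$. Since $U^{\mathrm{a}}\in\mu^{-1}\ml{O}_1$ and $\langle q\rangle\lesssim\mu\langle q/\mu\rangle$, we obtain \eqref{H1}.

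Each term of $H_2$ is at least quadratic and contains a derivative. The first inequality of Proposition \ref{Prop_Moser} gives the $H^3$ bound, and also $\|H_2\|_{W^{2,4}}\lesssim w\|\nabla W\|_{W^{3,4}}$. The second inequality gives $\|\nabla W\|_{W^{3,4}}^2\lesssim w\|\nabla W\|_6$.

For \eqref{J1}, we expand $\partial^\alpha(\ml{N}(U)-\ml{N}(U^{\mathrm{a}}))$ and put all factors from $U^{\mathrm{a}}$ in $L^\infty$. The only term with $N+2$ derivatives on one factor of $W$ is $\nu G^{jk}(U)\partial_j\partial_k\partial^\alpha W'$, which is bounded by $(A+w)\ml{D}^{1/2}$. Proposition \ref{Prop_Moser}, applied to $W$ or to $\nabla W$, bounds the other terms by $A\|W\|_{N+1}+w\|\nabla W\|_N$.

Finally, $J_\sigma$ is either zero or $-u\cdot\nabla W_\sigma-W_u\cdot\nabla U^{\mathrm{a}}_\sigma$. We integrate $\langle u\cdot\nabla\partial^\alpha W_\sigma,\partial^\alpha W_\sigma\rangle$ by parts and treat the remaining terms as before. This gives \eqref{J2}.
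\end{proof}
From \eqref{H1}, \eqref{H2}, \eqref{mu} and \eqref{Rest} we get
\begin{align}\label{HL1}
\int_T^{t_*}\|H_2\|_3\dd t\lesssim\XX\EE,\qquad\int_T^{t_*}\|H\|_3\dd t\preceq\EE+T^{-1}.
\end{align}

\subsection{Energy estimates}
\begin{prop}\label{Prop_Energy}
There is $K_2$, depending only on $N$, such that with $T_2:=\min\{t_*,\Lambda^{K_2}T\}$ the assumption \eqref{boot} implies
\begin{align*}
\EE^2\preceq T^{-2}+\sup_{[T,T_2]}\|W\|_{-1}^2.
\end{align*}
\end{prop}
\begin{proof}
We use a compensated energy of the type found in \cite{Ka,Da1}. With $V=\partial^\alpha W$ and a small constant $\epsilon>0$, let
\begin{align*}
\ml{E}:=\sum_{|\alpha|\leqslant N}\Big(\langle SV,V\rangle+\nu^2\langle S\nabla V,\nabla V\rangle+\epsilon\nu\langle V_u,\nabla V_\sigma\rangle\Big)\approx\|W\|_N^2+\nu^2\|\nabla W\|_N^2.
\end{align*}
The first two terms dissipate $\nu\|\nabla V'\|^2+\nu^3\|\nabla^2V'\|^2$. For the third term, \eqref{Weq} gives
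\begin{align*}
\frac{\mathrm{d}}{\mathrm{d}t}\nu\langle V_u,\nabla V_\sigma\rangle\leqslant-\frac{\nu}{2\gamma}\|\nabla V_\sigma\|^2+C\nu\|\nabla V'\|^2+C\nu^3\|\nabla^2V'\|^2+C\nu\|\partial^\alpha H\|\|\nabla V\|.
\end{align*}
For small $\epsilon$, the total dissipation is thus at least $c_1\nu\ml{D}$ with $c_1>0$.

The residual contributes $O(\|R\|_{N+1}\ml{E}^{1/2})$. In the term $\nu^2\langle S\nabla\partial^\alpha J,\nabla V\rangle$ we use \eqref{J2} for the first component, and move one derivative onto $V'$ in the others. Apart from the part covered by \eqref{J2}, the source $J$ then contributes $O\big(\|J\|_N(\|W\|_N+\nu\ml{D}^{1/2})\big)$. By \eqref{J1},
\begin{align*}
\frac{\mathrm{d}\ml{E}}{\mathrm{d}t}+c_1\nu\ml{D}\lesssim A\ml{E}+(A+w)\ml{E}^{1/2}\ml{D}^{1/2}+\nu(A+w)\ml{D}+\|R\|_{N+1}\ml{E}^{1/2}.
\end{align*}
By \eqref{mu}, $A+A^2/\nu\lesssim\Lambda^{K_1}/(t\mu)$ for some $K_1=K_1(N)$. Since $A+w$ is small, Young's inequality yields
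\begin{align}\label{Eineq}
\frac{\mathrm{d}\ml{E}}{\mathrm{d}t}+\frac{c_1}{2}\nu\ml{D}\lesssim\Big(\frac{\Lambda^{K_1}}{t\mu}+\frac{w^2}{\nu}\Big)\ml{E}+\|R\|_{N+1}\ml{E}^{1/2}.
\end{align}

Let $K_2:=2K_1+1$. On $[T,T_2]$ we use $\Lambda^{K_1}/(t\mu)\leqslant\Lambda^{K_1+1}\nu$. Splitting frequencies at $|\xi|^2=1/\eta$ gives
\begin{align*}
\ml{E}\lesssim(\eta+\nu^2)\ml{D}+\eta^{-N-1}\|W\|_{-1}^2\qquad(0<\eta\leqslant1).
\end{align*}
We take $\eta$ to be a small multiple of $\Lambda^{-K_1-1}$, so that $\nu^2\leqslant\eta$. The first term on the right of \eqref{Eineq} is then at most $c_1\nu\ml{D}/4+C\Lambda^K\nu\|W\|_{-1}^2$. Since $\nu T_2\preceq1$ and $\XX\leqslant1$, Gronwall's inequality, \eqref{Rest} and \eqref{Wdata} prove the assertion on $[T,T_2]$.

If $t_*>T_2$, then
\begin{align*}
\int_{T_2}^\infty\frac{\Lambda^{K_1}}{t\mu}\dd t\lesssim\Lambda^{K_1}(\nu T_2)^{-1/2}=1.
\end{align*}
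So Gronwall's inequality applies directly to \eqref{Eineq} on $[T_2,t_*]$.
\end{proof}

\subsection{Stability of the shock layers in $H^{-1}$}
The next estimate is the core of the paper.
\begin{prop}\label{Prop_Neg}
Under \eqref{boot} we have
\begin{align*}
\sup_{[T,T_2]}\|W\|_{-1}^2\preceq T^{-2}+T^{-1}\EE+(T^{-1/2}+\XX)\EE^2.
\end{align*}
\end{prop}
\begin{proof}
Let $Y:=(1-\Delta)^{-1}W$ and
\begin{align*}
\Gamma^2:=\sum_{|\alpha|\leqslant3}|\Pi\,\partial^\alpha Y|^2+\sum_{|\alpha|\leqslant2}|\curl\partial^\alpha Y_u|^2.
\end{align*}

\noindent\underline{Part I: The components that cross the pulse.} We claim that
\begin{align}\label{ghost}
\int_T^{T_2}\|\langle q\rangle^{-1}\Gamma\|^2\dd t\preceq(\EE+T^{-1})^2.
\end{align}
Put $h:=\nu\ml{B}W+H$, so that $W_t+\ml{A}W=h$. By \eqref{HL1} and $\nu T_2\preceq1$,
\begin{align*}
\int_T^{T_2}\|h\|_1\dd t\preceq\EE+T^{-1}.
\end{align*}
The weight $\zeta:=2+\arctan q\approx1$ satisfies $\zeta_t=-\langle q\rangle^{-2}$ and $\nabla\zeta=\langle q\rangle^{-2}\omega$. For $V=\partial^\alpha Y$ and $h_\alpha:=\partial^\alpha(1-\Delta)^{-1}h$, we obtain
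\begin{align*}
\frac{\mathrm{d}}{\mathrm{d}t}\int\zeta\,SV\cdot V\dd x+\int\langle q\rangle^{-2}S(I-\ml{A}(\omega))V\cdot V\dd x=2\int\zeta\,SV\cdot h_\alpha\dd x.
\end{align*}
Since $\partial_t\curl V_u=\curl(h_\alpha)_u$, we also have
\begin{align*}
\frac{\mathrm{d}}{\mathrm{d}t}\int\zeta|\curl V_u|^2\dd x+\int\langle q\rangle^{-2}|\curl V_u|^2\dd x=2\int\zeta\curl V_u\cdot\curl(h_\alpha)_u\dd x.
\end{align*}
For the indices that occur in $\Gamma$, both right-hand sides are $O(\|W\|_1\|h\|_1)$. Integration in time and \eqref{coercive} prove \eqref{ghost}.

\medskip
\noindent\underline{Part II: Reduction to one scalar and one direction.} In the layer, let $y:=\ell(Y)$. We claim that
\begin{align}\label{polar}
\partial^\alpha Y=\omega^\alpha\,(\partial_q^{|\alpha|}y)\,\ee+O(\Gamma)\qquad(|\alpha|\leqslant3).
\end{align}
Let $V=\partial^\alpha Y$ with $|\alpha|\leqslant2$, and put $\xi_j:=\ell(\partial_jV)$. Then $\partial_jV=\xi_j\ee+O(\Gamma)$. The velocity component of $\ee$ is $\omega$, so $\curl V_u=\xi\times\omega+O(\Gamma)$. Hence $|\xi\times\omega|\lesssim\Gamma$, that is, every derivative of $V$ orthogonal to $\omega$ is $O(\Gamma)$.

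The tensor $\nabla^nY$ is symmetric, so this applies to each of its indices. Since $\partial_q\omega=0$, it follows that $\nabla^nY=\omega^{\otimes n}\partial_q^nY+O(\Gamma)$ and $\partial_q^nY=(\partial_q^ny)\ee+O(\Gamma)$ for $n\leqslant3$. This is \eqref{polar}. With $z:=y-y_{qq}$ we have in particular
\begin{align}\label{polar2}
Y=y\ee+O(\Gamma),\qquad W=z\ee+O(\Gamma),\qquad\nabla W=z_q\,\omega\otimes\ee+O(\Gamma).
\end{align}

\noindent\underline{Part III: The one-sided bound.} Let $\ml{E}_{-1}:=\langle SW,Y\rangle\approx\|W\|_{-1}^2\approx\|Y\|_1^2$. The operator $(1-\Delta)^{-1}$ commutes with $\ml{A}$ and $\ml{B}$, so
\begin{align*}
\frac12\frac{\mathrm{d}\ml{E}_{-1}}{\mathrm{d}t}\leqslant\langle SH,Y\rangle.
\end{align*}
Proposition \ref{Prop_App}, \eqref{rules} and $\nu\leqslant1/T$ give
\begin{align*}
H_1=r^{-1}\big(\varphi\,Q(\ee,\nabla W)+\varphi_q\,Q(W,\omega\otimes\ee)\big)+\widetilde H_1,\qquad\|\widetilde H_1\|\preceq(Tt)^{-1}\|W\|_2.
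\end{align*}
We insert \eqref{polar2}. We have $SQ_\omega\cdot\ee=-2g$ by \eqref{coeff}, and $\langle q\rangle(|\varphi|+|\varphi_q|)\preceq1$ by \eqref{tame}. Therefore
\begin{align*}
\langle S(H_1-\widetilde H_1),Y\rangle=-2g\iint(\varphi z)_q\,y\,r\dd q\dd\omega+\ml{I},\qquad|\ml{I}|\preceq t^{-1}\|\langle q\rangle^{-1}\Gamma\|\,\|W\|_1.
\end{align*}
Two integrations by parts in $q$ give
\begin{align*}
-\iint(\varphi z)_q\,y\,r\dd q\dd\omega=\int\frac1r\Big(\varphi yy_q+\frac12\varphi_qy_q^2\Big)\dd x+\int\frac{r_q}{r^2}\,\varphi\Big(zy+\frac12y_q^2\Big)\dd x.
\end{align*}
The last integral is $O(t^{-2}\|W\|^2)$. In the first integral, $\varphi_q$ multiplies a square, so only an upper bound for $\varphi_q$ is needed. By \eqref{Oleinik}, this integral is at most
\begin{align*}
Ct^{-1}\big(1+\ln(t/T)\big)^{-1/2}\ml{E}_{-1}.
\end{align*}
We have shown that
\begin{align*}
\frac{\mathrm{d}\ml{E}_{-1}}{\mathrm{d}t}\leqslant\frac{C\ml{E}_{-1}}{t(1+\ln(t/T))^{1/2}}+C\Lambda^K\Big(\frac{\|\langle q\rangle^{-1}\Gamma\|}{t}+\frac{\EE}{Tt}+\|H_2\|+\|R\|\Big)\EE.
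\end{align*}
The Gronwall factor on $[T,T_2]$ is at most $\exp\big(C(1+K_2\ln\Lambda)^{1/2}\big)\lesssim\Lambda$. By \eqref{ghost} and the Cauchy--Schwarz inequality,
\begin{align*}
\int_T^{T_2}t^{-1}\|\langle q\rangle^{-1}\Gamma\|\dd t\preceq T^{-1/2}(\EE+T^{-1}).
\end{align*}
The other terms are bounded by \eqref{HL1}, \eqref{Rest} and \eqref{Wdata}.
\end{proof}

We now combine Propositions \ref{Prop_Energy} and \ref{Prop_Neg}. By \eqref{boot} and the choice of $c$, the term $(T^{-1/2}+\XX)\EE^2$ can be absorbed. Hence
\begin{align}\label{Efinal}
\EE\preceq T^{-1}.
\end{align}

\subsection{Dispersive estimates}
The bound \eqref{Efinal} and Sobolev's inequality give only $\XX\preceq1$. To gain a power of $T$, we split $W$ into acoustic and diffusive modes.
\begin{prop}\label{Prop_X}
Under \eqref{boot} we have $\XX\preceq T^{-1/4}+\XX^{4/3}$.
\end{prop}
\begin{proof}
Let $W_p:=(W_\sigma+W_\vartheta)/\gamma$, define $H_p$ in the same way, and put
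\begin{align*}
Z:=(W_p,\mb{Q}W_u),\qquad v:=\mb{P}W_u,\qquad s:=W_p-W_\sigma+(\gamma-1)\kappa\diver W_u.
\end{align*}
Then
\begin{align*}
w\lesssim\|Z\|_{W^{1,\infty}}+\|(v,s)\|_{W^{1,\infty}}+\nu\|\nabla W\|_3.
\end{align*}
The last term contributes $O(\EE)$ to $\XX$.

\medskip
\noindent\underline{Part I: The acoustic modes.} With $h=\nu\ml{B}W+H$ as before, $Z$ solves the linear acoustic system with source $(h_p,\mb{Q}h_u)$. Let $I\subset[T,t_*]$ be an interval of length at most $1/\nu$, and let $t_0\in I$. We apply Proposition \ref{Prop_Str} to the derivatives of $Z$ up to order two. The embedding $W^{2,12}\subset W^{1,\infty}$ and H\"older's inequality in time give
\begin{align*}
\|Z\|_{L^2(I,W^{1,\infty})}\lesssim\nu^{-1/4}\Big(\|\nabla W(t_0)\|_2+\Big(\nu\int_I\|\nabla W\|_4^2\dd t\Big)^{1/2}+\int_I\|H\|_3\dd t\Big).
\end{align*}
Divide $[T,t_*]$ into intervals of length $1/\nu$ and at most one shorter interval. On each full interval, choose $t_0$ with $\|\nabla W(t_0)\|_2^2\leqslant\nu\int_I\|\nabla W\|_2^2\dd t$. On the shorter one, use $\|\nabla W(t_0)\|_2\lesssim\EE$. Summing the squares and using \eqref{HL1} and \eqref{Efinal}, we find
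\begin{align*}
\nu^{-1/2}\|Z\|_{L^2([T,t_*],W^{1,\infty})}\preceq\nu^{-3/4}T^{-1}\preceq T^{-1/4}.
\end{align*}

\noindent\underline{Part II: Vorticity and entropy.} By \eqref{Weq} we have $v=\mb{P}\tilde v$, where $\tilde v(T)=W_u(T)$ and
\begin{align*}
\tilde v_t-\nu\Delta\tilde v&=H_u,\\
s_t-\kappa\Delta s&=H_p-H_\sigma+(\gamma-1)\kappa\diver H_u+(\gamma-1)\kappa(b\nu-\kappa)\Delta\diver W_u.
\end{align*}
We apply Proposition \ref{Prop_Heat} to $\tilde v$, $s$ and their first derivatives. The terms from $H_2-R$ are taken as $h_1$, those from $H_1$ as $h_2$, and the last term as $\diver h_3$. The contribution of $(v,s)$ to $\XX$ is $\nu^{-1}=\Lambda T$ times the right-hand side of \eqref{heat}. We estimate its parts in turn.

By \eqref{Wdata} and \eqref{Rest}, the initial value and $R$ contribute
\begin{align*}
\preceq T\,(T^{-3/2})^{2/3}(T^{-1})^{1/3}=T^{-1/3}.
\end{align*}
By \eqref{H2} and H\"older's inequality, $\int\|H_2\|_{W^{2,4}}\dd t\lesssim\XX^{3/2}(\nu\EE)^{1/2}$. Together with \eqref{HL1} and \eqref{Efinal}, this shows that $H_2$ contributes
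\begin{align*}
\lesssim\nu^{-1}\big(\XX^{3/2}(\nu\EE)^{1/2}\big)^{2/3}(\XX\EE)^{1/3}=\XX^{4/3}(\EE/\nu)^{2/3}\preceq\XX^{4/3}.
\end{align*}
By \eqref{H1}, the term $H_1$ contributes $\preceq\nu^{-1}T^{-1/2}\EE\preceq T^{-1/2}$. Finally, $h_3$ contributes $\lesssim\nu^{1/2}\|\nabla W\|_{L^2H^3}\lesssim\EE$.
\end{proof}

\subsection{Existence of the global solution}
Under \eqref{boot} we have $\Lambda^K\XX^{1/3}\leqslant T^{1/50-1/24}$. Proposition \ref{Prop_X} therefore gives $\XX\preceq T^{-1/4}$. For large $T$, this bound and \eqref{Efinal} improve both inequalities in \eqref{boot} by a factor of two.

The quantities $\EE$ and $\XX$ are continuous in $t_*$, and \eqref{boot} holds strictly at $t_*=T$. Hence \eqref{boot} holds on the whole interval of existence. It keeps $U$ small in $L^\infty$ and, for fixed $\nu$, bounded in $H^{N+1}$. So the solution is global, and
\begin{align*}
\EE\preceq T^{-1},\qquad\nu^{1/2}\XX\preceq T^{-3/4}
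\end{align*}
on $[T,\infty)$. The difference $U^{\mathrm{a}}-U^*\in\ml{O}_2$ satisfies the bounds \eqref{main1} and \eqref{main2} by \eqref{Lp}. This proves Theorem \ref{Thm_Global}.\qed

\section{Singular limit for the vanishing viscosity and Landau's law}
Let $f^0(\tau,q,\omega)$ be the entropy solution of
\begin{align*}
f^0_\tau+f^0f^0_q=0,\qquad f^0|_{\tau=0}=f_0,
\end{align*}
evaluated at $\tau=\tau(t,\omega)$. For a spherical front, $\tau=g\ln(t/T)$, and in general $\tau=g\ln(t/T)+O(1)$. With $M(\omega):=\max_q\Psi_0(q,\omega)\geqslant0$, Landau's N-wave is
\begin{align*}
f^{\mathrm{L}}:=\frac{q}{\tau}\quad\mbox{if }|q|<(2M\tau)^{1/2},\qquad f^{\mathrm{L}}:=0\quad\mbox{otherwise}.
\end{align*}
Both functions are supported in $|q|\lesssim1+\tau^{1/2}$, where $\chi(q/t)=1$. We write $\|\cdot\|_*$ for the norm of $L^2(\mb{R}\times\mb{S}^2)$.

\begin{theorem}\label{Thm_Landau}
The solutions in Theorem \ref{Thm_Global} satisfy, for all $t\geqslant T$,
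\begin{align}
\|U(t)-r^{-1}f^0\ee\|&\lesssim T^{-1/2}+(\nu t)^{1/4},\label{lim1}\\
\Big|\delta\int_T^t\|\nabla u\|^2\dd t'-\big(\|f_0\|_*^2-\|f^0\|_*^2\big)\Big|&\lesssim T^{-1/2}+(\nu t)^{1/4}.\label{lim2}
\end{align}
For $t\geqslant2T$ they also satisfy
\begin{align}\label{lim3}
\|U(t)-r^{-1}f^{\mathrm{L}}\ee\|\lesssim T^{-1/2}+(\nu t)^{1/4}+\big(\ln(t/T)\big)^{-1/2}.
\end{align}
\end{theorem}

\begin{remark}
After the rescaling $(t,x)\mapsto(t,x)/T$, the front $\Sigma$ is fixed. The length and amplitude of the pulse are of order $\lambda=1/T$, and the viscosity is $\lambda^2/\Lambda$. Let $T,\Lambda\to\infty$ within \eqref{range}. Then \eqref{lim1} justifies weakly nonlinear geometric optics on every bounded interval of rescaled time, with the entropy solution as the profile. By \eqref{lim2}, the viscous dissipation converges to the energy lost in the shocks of $f^0$. Since $\|f^0\|_*\to0$ as $\tau\to\infty$, this limit is eventually positive for every $\Psi_0\neq0$.
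\end{remark}
\begin{remark}
The wave $r^{-1}f^{\mathrm{L}}$ has height of order $t^{-1}(\ln(t/T))^{-1/2}$ and length of order $(\ln(t/T))^{1/2}$. Also
\begin{align*}
\|f^{\mathrm{L}}\|_*^2=\frac23\int_{\mb{S}^2}(2M)^{3/2}\tau^{-1/2}\dd\omega.
\end{align*}
If $\Psi_0$ is positive somewhere, the relative error in \eqref{lim3} therefore tends to zero whenever $t/T\to\infty$ and $\nu t\ln(t/T)\to0$. Up to the logarithm, this is the whole interval between shock formation and viscous absorption.
\end{remark}

\begin{proof}
What remains concerns the scalar equation and follows classical lines \cite{Lax}. We include it to show that the bounds are uniform in $\omega$. By the Hopf--Lax formula, $f^0=-\Psi^0_q$ with
\begin{align*}
\Psi^0(\tau,q)=\max_{a\in\mb{R}}\big(\Psi_0(q+a\tau)-\tfrac12a^2\tau\big).
\end{align*}
Let $P_t:=\mathrm{e}^{D(t-T)\partial_q^2}$. By Jensen's inequality, $P_t\Psi^0$ is a supersolution of \eqref{Burgers}. For every $a$, the function $(P_t\Psi_0)(q+a\tau)-a^2\tau/2$ is a subsolution. Both $\Psi_0$ and $\Psi^0$ are uniformly Lipschitz in $q$, so comparison gives $|\Psi-\Psi^0|\lesssim(\nu t)^{1/2}$. The total variations of $f$ and $f^0$ in $q$ do not increase. Integrating by parts, we obtain
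\begin{align}\label{ff0}
\int|f-f^0|^2\dd q\leqslant\sup_q|\Psi-\Psi^0|\,\big(\mathrm{TV}f+\mathrm{TV}f^0\big)\lesssim(\nu t)^{1/2}.
\end{align}
Since $\mathrm{d}x=r^2\dd q\dd\omega$ and $\chi f^0=f^0$, the estimates \eqref{ff0} and \eqref{main1} imply \eqref{lim1}.

Next, \eqref{Burgers} gives $\delta\int_T^t\|f_q\|_*^2\dd t'=\|f_0\|_*^2-\|f(t)\|_*^2$. The gradient of the velocity component of $U^*$ equals $r^{-1}\chi f_q\,\omega\otimes\omega$ modulo $\ml{O}_2$. By \eqref{main1}, \eqref{Lp} and \eqref{tame},
\begin{align*}
\Big|\Big(\delta\int_T^t\|\nabla u\|^2\dd t'\Big)^{1/2}-\Big(\delta\int_T^t\|f_q\|_*^2\dd t'\Big)^{1/2}\Big|\preceq T^{-1}.
\end{align*}
Together with \eqref{ff0}, this proves \eqref{lim2}.

Finally, let $\Psi_0$ be supported in $|q|\leqslant q_0$, and let $\tau\gtrsim1$. The Hopf--Lax formula gives
\begin{align*}
\max\Big\{M-\frac{(|q|+q_0)^2}{2\tau},-\frac{q_0^2}{2\tau}\Big\}\leqslant\Psi^0\leqslant\Big(M-\frac{(|q|-q_0)_+^2}{2\tau}\Big)_+,
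\end{align*}
and $\Psi^0=0$ for $|q|\geqslant q_0+(2M\tau)^{1/2}$. Hence $\Psi^0$ differs by $O(\tau^{-1/2})$ from $(M-q^2/(2\tau))_+$, whose $q$-derivative is $-f^{\mathrm{L}}$. Both $f^0$ and $f^{\mathrm{L}}$ have derivative at most $1/\tau$ and support of length $O(\tau^{1/2})$. Their total variations are thus $O(\tau^{-1/2})$. As in \eqref{ff0}, we get $\int|f^0-f^{\mathrm{L}}|^2\dd q\lesssim\tau^{-1}$, and \eqref{lim3} follows from \eqref{lim1}.
\end{proof}

\section{Concluding remarks: The range of the Gol'dberg number}
The proof uses the nonlinearity only through \eqref{coeff} and the two properties listed after it. It therefore also covers viscosities and heat conductivities that depend smoothly on the density and the temperature.

The exponent $c$ is small, and we have not tried to optimize it. The theorems concern a joint limit of small amplitude and small viscosity. They say nothing about $\nu\to0$ at fixed $T$, which would require multidimensional weak solutions of the Euler equations. We expect that the ray approximation cannot resolve shock layers in $H^N$ once $\Lambda$ exceeds a large power of $T$, because diffraction should then affect the layers and their oblique collisions. Focusing fronts also remain open.

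\appendix
\section{Tools from harmonic analysis}
The first two results are standard; see \cite[Chapter 13]{Tay} and \cite{GV}.
\begin{prop}[Moser and Gagliardo--Nirenberg inequalities]\label{Prop_Moser}
Let $1<n<\infty$ and $|\alpha_1|+\dots+|\alpha_k|=m$. Then
\begin{align*}
\|\partial^{\alpha_1}h\cdots\partial^{\alpha_k}h\|_{L^n}\lesssim\|h\|_{L^\infty}^{k-1}\|\nabla^mh\|_{L^n},\qquad\|\nabla^mh\|_{L^4}^2\lesssim\|h\|_{L^\infty}\|\nabla^{2m}h\|.
\end{align*}
\end{prop}
\begin{prop}[Strichartz estimate]\label{Prop_Str}
Let $Z=(Z_1,Z_2)$ solve $\partial_tZ_1+\diver Z_2=h_1$ and $\partial_tZ_2+\nabla Z_1=h_2$ on $I\times\mb{R}^3$, where $Z_2$ and $h_2$ are gradients. Then, for every $t_0\in I$,
\begin{align*}
\|Z\|_{L^4(I,L^{12})}\lesssim\|\nabla Z(t_0)\|+\|\nabla(h_1,h_2)\|_{L^1(I,L^2)}.
\end{align*}
\end{prop}
\begin{prop}[Heat equation]\label{Prop_Heat}
Let $\nu'\approx\nu$, and let $y_t-\nu'\Delta y=h_1+h_2+\diver h_3$ on $[T,t_*]$. Then
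\begin{align}\label{heat}
\nu^{1/2}\|y\|_{L^2L^\infty}&\lesssim\|y(T)\|_{L^4}^{2/3}\|y(T)\|^{1/3}+\|h_1\|_{L^1L^4}^{2/3}\|h_1\|_{L^1L^2}^{1/3}\notag\\
&\quad+\sum_{|\alpha|\leqslant1}\|\langle q\rangle\partial^\alpha h_2\|_{L^2L^2}+\nu^{-1/2}\|h_3\|_{L^2H^1}.
\end{align}
For vector fields, the same bound holds with $\mb{P}y$ on the left-hand side.
\end{prop}
\begin{proof}
By linearity we may treat the four contributions separately. We have
\begin{align*}
\|\mathrm{e}^{\nu't\Delta}h\|_{L^\infty}\lesssim\min\big\{(\nu t)^{-3/8}\|h\|_{L^4},\ (\nu t)^{-3/4}\|h\|\big\}.
\end{align*}
The $L^2(0,\infty)$ norm of the right-hand side is $\lesssim\nu^{-1/2}\|h\|_{L^4}^{2/3}\|h\|^{1/3}$. This handles $y(T)$, and also $h_1$ by the inequalities of Minkowski and H\"older.

For $h_2$ we use the weight $\zeta=2+\arctan q$:
\begin{align*}
\frac{\mathrm{d}}{\mathrm{d}t}\int\zeta y^2\dd x+\int\Big(\frac{y^2}{\langle q\rangle^2}+2\nu'\zeta|\nabla y|^2\Big)\dd x=\int\Big(2\zeta yh_2-2\nu'\frac{y\,\omega\cdot\nabla y}{\langle q\rangle^2}\Big)\dd x.
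\end{align*}
For small $\nu$, Young's inequality gives $\nu\|\nabla y\|_{L^2L^2}^2\lesssim\|\langle q\rangle h_2\|_{L^2L^2}^2$. For $h_3$, the usual energy estimate gives $\nu\|\nabla y\|_{L^2L^2}^2\lesssim\nu^{-1}\|h_3\|_{L^2L^2}^2$. We apply both bounds also to $\nabla y$, and use $\|y\|_{L^\infty}\lesssim\|\nabla y\|_1$. The last assertion holds because $\mb{P}$ commutes with the heat flow and is bounded on $L^2$ and $L^4$.
\end{proof}

\end{document}
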